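\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{mathptmx}
\usepackage{parskip,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\db}{\bar\partial}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title[The corona problem off a Lipschitz graph]{Solving the corona problem off a Lipschitz graph of slope less than one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30H80, 30H05}
\keywords{Corona theorem, Denjoy domain, Lipschitz graph, Cauchy transform, trace norm}

\begin{abstract}
The corona theorem is proved for the complement of an arbitrary compact
subset of a Lipschitz graph with constant less than one, and hence for
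the complement of an arbitrary compact subset of a $C^1$ curve.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega$ be a domain in the Riemann sphere $\widehat\C$, and write
$H^\infty(\Omega)$ for its algebra of bounded analytic functions. One
says that the corona theorem holds in $\Omega$ if, whenever
$f_1,\ldots,f_n\in H^\infty(\Omega)$ satisfy $\inf_\Omega\sum|f_j|^2>0$,
there are $g_1,\ldots,g_n\in H^\infty(\Omega)$ with
\begin{equation*}
  f_1g_1+\cdots+f_ng_n=1.
\end{equation*}
Equivalently, $\Omega$ is dense in the maximal ideal space of
$H^\infty(\Omega)$. L.\ Carleson proved that it holds in the unit disk.
See~\cite{Carleson62} or~\cite[Ch.\ VIII]{Garnett81}. The contour he
invented for this purpose became a basic tool of the subject. It is, for
instance, the first step in the theorem of G.\ A.\ Hjelle and A.\
Nicolau~\cite{Hjelle06} on approximation in modulus by interpolating
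Blaschke products. Its strength is an embedding inequality: the integral
of $|h|$ over the contour is controlled by the integral of $|h|$ over the
boundary, for every $h\in H^1$. No general substitute for this is
available when $\Omega$ is infinitely connected.

The corona theorem holds in finitely connected domains~\cite{Stout65},
and B.\ Cole showed that it fails on some Riemann surfaces.
See~\cite[Ch.\ 4]{Gamelin78}. For $\Omega=\widehat\C\setminus E$ with
$E\subset\R$, Carleson~\cite{Carleson83} proved it when $E$ is
homogeneous, that is, when $E$ fills a fixed proportion of every small
interval centered on it. See also~\cite{Jones85}. J.\ Garnett and P.\
Jones~\cite{Garnett85} then proved it for every closed $E\subset\R$.
Their argument depends on the symmetry $f(z)\mapsto\overline{f(\bar z)}$.
C.\ Moore~\cite{Moore87} extended their theorem to subsets of
$C^{1+\alpha}$ curves, and B.\ NewDelman~\cite{NewDelman11} treated
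homogeneous subsets of Lipschitz graphs. Certain square Cantor sets were
handled in~\cite{Handy09}. These results leave the following problem.

\begin{enumerate}
\item Does the corona theorem hold in $\widehat\C\setminus E$ for every
compact subset $E$ of a Lipschitz graph?
\end{enumerate}

To our knowledge no answer was known even for $C^1$ curves, nor for
graphs with arbitrarily small Lipschitz constant. We give a positive
answer when the constant is less than one. Nothing is assumed about $E$.

\begin{theorem}
\label{thm:main}
Let $A\colon\R\to\R$ be Lipschitz with constant $L<1$, let $E$ be a
compact subset of $\Gamma=\{x+iA(x)\colon x\in\R\}$, and let
$\Omega=\widehat\C\setminus E$. If $f_1,\ldots,f_n\in H^\infty(\Omega)$
satisfy
\begin{equation*}
  0<\delta^2\le\sum_j|f_j(z)|^2\le1,\qquad z\in\Omega,
\end{equation*}
then there are $g_1,\ldots,g_n\in H^\infty(\Omega)$ with
$\sum f_jg_j=1$ and $\|g_j\|_\infty\le C(n,\delta,L)$.
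\end{theorem}

\begin{corollary}
\label{cor:local}
Let $E\subset\C$ be compact. Suppose that near each of its points $E$
lies on a rotated Lipschitz graph with constant less than one. Then the
corona theorem holds in $\widehat\C\setminus E$. In particular it holds
when $E$ is any compact subset of a simple regular $C^1$ curve.
\end{corollary}

Here is an outline of the argument. Write $F=(f_1,\ldots,f_n)$. By
duality one has to estimate certain area integrals of the Cauchy
transform $h$ of a measure $\mu$ which annihilates the analytic
functions. The first step is an embedding inequality which takes the
place of the contour. For each dyadic box $Q$ along $\Gamma$, let $a$ and
$b$ be the values of $F$ at the two points of a vertical pair, one on each
side of $\Gamma$. We show that the integrals
\begin{equation*}
  \frac1{\ell(Q)}\int_Q|F-a|^2|F-b|^2|h|\dd A
\end{equation*}
have sum at most $C\|\mu\|$. The proof studies the matrix of moments of
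$F$ with respect to $\mu$. The trace norm of its Poisson integral is
subharmonic, while its Cauchy transform has rank one. The hypothesis $L<1$
lets us compare the two.

In the second step a smooth solution of $F\cdot\Psi=1$ is constructed by a
stopping time which follows the pair $\{a,b\}$. A local solution is
changed only near a point of the pair which has moved. In the last step
the cost of each change is bounded by the growth of a trace norm. The
trace norm is essential here. It registers a change on one side of
$\Gamma$ in proportion to the size of $h$ on that side, however large $h$
may be on the other.

Estimating by duality goes back to Carleson and to T.\ Wolff,
see~\cite[Ch.\ VIII]{Garnett81}, and the martingale view of the corona
problem to N.\ Varopoulos~\cite{Varopoulos80}. Pairing points across the
curve is suggested by the reflection in~\cite{Garnett85}. The matrix
inequalities we need are standard, see~\cite{Bhatia97}. The deduction of
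Corollary~\ref{cor:local} is T.\ Gamelin's localization~\cite{Gamelin70}.
No earlier corona theorem is used, so the case $A=0$ is a new proof of the
theorem of Garnett and Jones.

We do not settle Problem 1 for $L\ge1$. The hypothesis $L<1$ is essential
only in the inequality~\eqref{eq:sector} below, and this leads to a
further question.

\begin{enumerate}
\addtocounter{enumi}{1}
\item Does Lemma~\ref{lem:embedding} hold for every Lipschitz graph,
possibly with a higher power of $\omega_v$?
\end{enumerate}

\section{The embedding inequality}
Fix $F$ as in Theorem~\ref{thm:main}. It takes values in
$\Sigma=\{p\in\C^n\colon\delta\le|p|\le1\}$. We write
$p\cdot q=\sum p_jq_j$, and $\langle\,,\rangle$ for the Hermitian product.
Polynomials are normed by the $\ell^2$ norm of their coefficients. The
trace norm of a matrix $Y$ is $\|Y\|_1=\tr|Y|$, where $|Y|=(Y^*Y)^{1/2}$.
The constants $c$, $C$ and those implicit in $\lesssim$ depend only on
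$n$, $\delta$ and $L$. For $z\in\C$ put
\begin{equation*}
  x(z)=\re z,\qquad y(z)=\operatorname{Im}z-A(\re z),
\end{equation*}
so that $|y(z)|/2\le\dist(z,\Gamma)\le|y(z)|$.

We may assume that $E$ is not empty. Fix $t>0$ and let
\begin{equation*}
  X=\{z\in\widehat\C\colon\dist(z,E)\ge t\}.
\end{equation*}
Observe that $\partial X\subset\{|y|\le2t\}$. Let $\mathcal O(X)$ be the
algebra of functions analytic near $X$. A complex measure $\eta$ on
$\partial X$ will be called annihilating if $\int g\dd\eta=0$ for all
$g\in\mathcal O(X)$. Its Cauchy transform
\begin{equation*}
  \widehat\eta(z)=\frac1\pi\int\frac{\mathrm d\eta(\zeta)}{z-\zeta}
\end{equation*}
then vanishes off $X$ and is $O(|z|^{-2})$ at infinity. Testing $\eta$ on
difference quotients gives
\begin{equation}
\label{eq:module}
  \widehat{g\eta}=g\,\widehat\eta,\qquad g\in\mathcal O(X),
\end{equation}
almost everywhere on $X$ and at every interior point. Since
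$\db\widehat\eta=\eta$, we also have
\begin{equation}
\label{eq:stokes}
  \int\varphi\dd\eta=-\int_X\db\varphi\;\widehat\eta\dd A
\end{equation}
for every Lipschitz function $\varphi$ with compact support.

Let $N$ be a positive integer and put $s_m=2^{N-m}\cdot8t$. A node of
level $m$ is a pair $v=(m,l)$ with $0\le m\le N$ and $l\in\mathbb Z$. We
write $s_v=s_m$, $x_v=ls_m$ and
\begin{gather*}
  Q_v=\{z\in X\colon|x(z)-x_v|\le s_v,\ |y(z)|\le2s_v\},\qquad
  z_v^\pm=x_v+iA(x_v)\pm is_v,\\
  a_v=F(z_v^+),\qquad b_v=F(z_v^-),\qquad
  \omega_v(p)=|p-a_v|^2|p-b_v|^2 .
\end{gather*}
The points $z_v^\pm$ lie in the interior of $X$.

\begin{lemma}
\label{lem:embedding}
Let $\mu$ be an annihilating measure and $h=\widehat\mu$. Then
\begin{equation*}
  \sum_v\frac1{s_v}\int_{Q_v}\omega_v(F)\,|h|\dd A\lesssim\|\mu\| .
\end{equation*}
\end{lemma}

\begin{proof}
Let $e(p)$ be the column of all monomials in $p$ of degree at most two.
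Consider the measure $M=e(F)e(F)^T\mu$, whose values are symmetric
matrices. Let $\nu$ and $\mu'$ be the images of $M$ and $|\mu|$ under
$z\mapsto x(z)$. Let $\kappa_s(x)=s/(\pi(x^2+s^2))$ be the Poisson kernel
and put $u_s=\kappa_s*\nu$. For $j\ge1$ write $\tau_j=2^{-j}s$, and define
\begin{align*}
  d_j(x,s)&=\bigl(\kappa_{s-\tau_j}*\|u_{\tau_j}\|_1\bigr)(x)-\|u_s(x)\|_1\ \ge\ 0,\\
  \gamma(x,s)&=\sum_{j\ge1}2^{-j/2}d_j(x,s)+(t/s)^{1/2}(\kappa_s*\mu')(x).
\end{align*}
The function $I(s)=\int\|u_s(x)\|_1\dd x$ is non-increasing and bounded by
$C\|\mu\|$, and $\int d_j(x,s)\dd x=I(2^{-j}s)-I(s)$. Hence
$\sum_m\int d_j(x,s_m)\dd x\le Cj\|\mu\|$, and so
\begin{equation}
\label{eq:gamma}
  \sum_{m=0}^N\int_\R\gamma(x,s_m)\dd x\lesssim\|\mu\| .
\end{equation}
Fix a node $v$, write $s=s_v$, and fix $x\in[x_v,x_v+s]$. Let $P$ be a
polynomial of degree at most two and norm one, with $P(a_v)=P(b_v)=0$. We
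will prove that
\begin{equation}
\label{eq:local}
  \int_{Q_v}|P(F)|^2|h|\dd A\lesssim s^2\gamma(x,s).
\end{equation}
This is enough, because $\omega_v$ is the sum of the squared moduli of the
$n^2$ polynomials $(p-a_v)_j(p-b_v)_k$, and we may average over $x$ and
use~\eqref{eq:gamma}. From now on we abbreviate $d_j=d_j(x,s)$ and
$\gamma=\gamma(x,s)$.

1. Call a function $K$ on the strip $\{|y|\le s/4\}$ admissible if
\begin{equation*}
  |K(\zeta)|\lesssim\kappa_s(x(\zeta)-x),\qquad
  |K(\zeta)-K(\zeta')|\lesssim
    \Bigl(\frac{|\zeta-\zeta'|}s\Bigr)^{1/2}\kappa_s(x(\zeta)-x)
\end{equation*}
whenever $|\zeta-\zeta'|\le2s$. The strip contains $\partial X$. For real
$w$ let $\widetilde K(w)=K(w+iA(w))$, and put
$K_j=\widetilde K-\kappa_{\tau_j}*\widetilde K$. Then
\begin{equation}
\label{eq:Kj}
  |K_j(w)|\lesssim2^{-j/2}\kappa_s(w-x).
\end{equation}
Indeed, in the convolution one uses the H\"older condition for increments
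of size at most $s$. For larger increments one uses
$\kappa_{\tau_j}\lesssim2^{-j}\kappa_s$ and
$\kappa_s*\kappa_s\lesssim\kappa_s$. By the semigroup property,
$\kappa_{\tau_j}*\widetilde K-\kappa_{\tau_{j-1}}*\widetilde K=\kappa_{\tau_j}*K_j$.
Summing this over $j>J$ gives, for any $J\ge1$,
\begin{equation}
\label{eq:expansion}
  \int K\dd M=\int_\R\widetilde K\,u_{\tau_J}\dd w
    +\sum_{j>J}\int_\R K_j\,u_{\tau_j}\dd w+O(\gamma).
\end{equation}
The error comes from projecting $M$ vertically onto $\Gamma$. This moves
points by at most $2t$, so the error is bounded by a multiple of the last
term in the definition of $\gamma$.

2. Let $Z=W|Z|$ be the polar decomposition of a matrix, with $W$ unitary,
and put $d(Z)=\tr|Z|-\re\tr Z$. The squared Hilbert--Schmidt norm of
$(W-\mathrm{Id})|Z|^{1/2}$ equals $2d(Z)$. Therefore, for every vector
$\xi$,
\begin{equation}
\label{eq:polar}
  \bigl|(Z-|Z|)\xi\bigr|^2\le2d(Z)\,\langle|Z|\xi,\xi\rangle .
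\end{equation}
Choose a unitary matrix $U$ with $U^*u_s(x)=|u_s(x)|$. Put
$Z_j(w)=U^*u_{\tau_j}(w)$ and $\pi_j(w)=\kappa_{s-\tau_j}(w-x)$. The
weights $\pi_j$ are comparable to $\kappa_s(w-x)$ uniformly in $j$, and
\begin{equation*}
  \int\pi_jZ_j\dd w=|u_s(x)|,\qquad\int\pi_j\,d(Z_j)\dd w=d_j .
\end{equation*}
For a unit vector $\xi$ define
\begin{equation*}
  q(\xi)=\langle|u_s(x)|\xi,\xi\rangle,\qquad
  q_j(\xi)=\int\pi_j\langle|Z_j|\xi,\xi\rangle\dd w .
\end{equation*}
By~\eqref{eq:polar} and the Cauchy--Schwarz inequality,
\begin{equation}
\label{eq:defect}
  \int\pi_j\bigl|(Z_j-|Z_j|)\xi\bigr|\dd w\le\bigl(2d_jq_j(\xi)\bigr)^{1/2}.
\end{equation}
In particular $|q_j-q|\le q_j/2+d_j$, so that
\begin{equation}
\label{eq:compare}
  q_j\le2q+2d_j,\qquad q\le2q_j+d_j .
\end{equation}
It follows that for unit vectors $\xi$ and $\xi'$,
\begin{equation}
\label{eq:absolute}
  \int\pi_j|\langle Z_j\xi,\xi'\rangle|\dd w
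    \le\bigl(q_j(\xi)q_j(\xi')\bigr)^{1/2}+\bigl(2d_jq_j(\xi)\bigr)^{1/2}
    \lesssim q(\xi)+q(\xi')+d_j .
\end{equation}

Now let $\xi$ be the coefficient vector of $P$, so that $P=\xi^Te$, and
let $\xi'=U^*\bar\xi$. For any matrix $Y$ we have
$\langle U^*Y\xi,\xi'\rangle=\xi^TY\xi$. So~\eqref{eq:Kj},
\eqref{eq:expansion} with $J=1$, and~\eqref{eq:absolute} give
\begin{equation}
\label{eq:anyK}
  \Bigl|\int K\,P(F)^2\dd\mu\Bigr|\lesssim q(\xi)+q(\xi')+\gamma
\end{equation}
for every admissible $K$.

3. We claim that $q(\xi)+q(\xi')\lesssim\gamma$. Let $z_0=x_v+iA(x_v)$ and
consider the admissible function
\begin{equation*}
  K^0(\zeta)=\frac s{\pi(\zeta-z_v^+)(\zeta-z_v^-)}
    =\frac s{\pi\bigl((\zeta-z_0)^2+s^2\bigr)} .
\end{equation*}
If $\zeta=w+iA(w)$, the number $(\zeta-z_0)^2+s^2$ has real part at least
$(1-L^2)(w-x_v)^2+s^2$ and modulus at most $2(w-x_v)^2+s^2$. Since $L<1$,
\begin{equation}
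\label{eq:sector}
  \re\widetilde K^0(w)\ge c\,\kappa_s(w-x).
\end{equation}
On the other hand, partial fractions and~\eqref{eq:module} show that
\begin{equation*}
  M_0=\int K^0\dd M
    =\frac1{2i}\Bigl(h(z_v^-)\,e(b_v)e(b_v)^T-h(z_v^+)\,e(a_v)e(a_v)^T\Bigr).
\end{equation*}
Hence $M_0\xi=0$ and $\xi^TM_0=0$. This gives
$\langle U^*M_0\theta,\theta\rangle=0$ both for $\theta=\xi$ and for
$\theta=\xi'$.

Insert~\eqref{eq:expansion} in this identity and take real parts. In the
first term we use~\eqref{eq:sector} and~\eqref{eq:defect}, and in the sum
we use~\eqref{eq:Kj} and~\eqref{eq:absolute}. The result is
\begin{equation*}
  0\ge c\,q_J(\theta)-C\bigl(d_Jq_J(\theta)\bigr)^{1/2}
    -C\sum_{j>J}2^{-j/2}\bigl(q(\theta)+d_j\bigr)-C\gamma ,
\end{equation*}
with constants independent of $J$. By~\eqref{eq:compare},
\begin{equation*}
  q(\theta)\le C2^{-J/2}q(\theta)+Cd_J+C\gamma .
\end{equation*}
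Fix $J$ with $C2^{-J/2}\le1/2$. Since $d_J\le2^{J/2}\gamma$, the claim
follows.

4. Let $g=P(F)^2h$, and choose a unimodular function $\epsilon$ with
$\epsilon g=|g|$ on $Q_v$. Define
\begin{equation*}
  K(\zeta)=\frac1{\pi s^2}\int_{Q_v}\epsilon(z)
    \Bigl(\frac1{z-\zeta}-\frac1{z_v^+-\zeta}\Bigr)\dd A(z).
\end{equation*}
This function is admissible. For $|\zeta-z_0|\ge10s$ the bracket is
$O(s|\zeta-z_0|^{-2})$ and its derivative in $\zeta$ is
$O(s|\zeta-z_0|^{-3})$. For the remaining $\zeta$ in the strip, rescale to
$s=1$ and recall that the Cauchy transform of a bounded function with
bounded support is H\"older continuous of every order less than one. Since
$g(z_v^+)=0$, Fubini's theorem and~\eqref{eq:module} give
\begin{equation*}
  \int K\,P(F)^2\dd\mu=\frac1{s^2}\int_{Q_v}|g|\dd A .
\end{equation*}
Now~\eqref{eq:local} follows from~\eqref{eq:anyK} and the claim.
\end{proof}

\section{Construction of a smooth solution}
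Put $\rho=\delta/100$ and $r=\rho/10$. Choose $N$ so large that
$|F-F(\infty)|<r$ on $\{|y|\ge s_1\}$. None of the constants below depends
on $N$ or $t$.

By a section we mean a smooth map $G\colon\C^n\setminus\{0\}\to\C^n$ with
$p\cdot G(p)=1$. An example is $G^*(p)=\bar p/|p|^2$. For $a\in\Sigma$ the
map $G^a(p)=\bar a/(\bar a\cdot p)$ solves the same equation, and it is
analytic and bounded by $2/\delta$ on the ball $B(a,\delta/2)$. Given a
section $G$ and $R\le\delta/4$, to \emph{patch} $G$ on $B(a,R)$ means to
replace it by $\psi G^a+(1-\psi)G$. Here $\psi$ is a standard cutoff,
equal to $1$ on $B(a,R)$ and supported in $B(a,2R)$. The result is again a
section.

The \emph{base} of a pair $\{a,b\}\subset\Sigma$ is the following section.
If $|a-b|\le20\rho$, patch $G^*$ on $B(a,25\rho)$. Otherwise patch $G^*$
on $B(a,5\rho)$ and on $B(b,5\rho)$. In both cases the base is analytic at
all points within $5\rho$ of $\{a,b\}$. Let $G_0$ be the base of
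$\{F(\infty),F(\infty)\}$. It is analytic within $5\rho$ of $\{a_v,b_v\}$
for every node $v$ of level $0$.

Next we need nested partitions of unity. Let
$\varphi_v(x)=\max(0,1-|x-x_v|/s_v)$. A \emph{path} of level $|\beta|=m$
is a sequence $\beta=(v_0,\ldots,v_m)$ of nodes of levels $0,\ldots,m$ for
which
\begin{equation*}
  \varphi_\beta=\varphi_{v_0}\varphi_{v_1}\cdots\varphi_{v_m}
\end{equation*}
is not identically zero. If $m\ge1$, deleting the last node gives the
parent $\beta^-$. We write $a_\beta$, $b_\beta$, $\omega_\beta$ for the
objects attached to the last node, and $Z_\beta=\{a_\beta,b_\beta\}$. A
path of level less than $N$ has finitely many children, and
$\varphi_\beta$ is the sum of their functions. Moreover
\begin{equation*}
  \sum_{|\beta|=m}\varphi_\beta=1,\qquad
  \sum_{|\beta|=m}|\varphi_\beta'|\le\sum_{l\le m}\frac2{s_l}\le\frac4{s_m}.
\end{equation*}
Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and
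supported in $[-2,2]$. Put $\chi_m(z)=\chi(y(z)/s_m)$ for $0\le m\le N$,
$\chi_{N+1}=0$, and
\begin{equation*}
  \Phi_\beta(z)=\chi_{|\beta|}(z)\,\varphi_\beta(x(z)).
\end{equation*}
On $\partial X$ we have $\Phi_\beta=\varphi_\beta(x)$. Consider the paths
whose last node is a given $v$, or those whose last node but one is $v$.
In either case the sum of $|\nabla\Phi_\beta|$ is at most $C/s_v$, and on
$X$ it vanishes off $Q_v$. So for $\mu$ and $h$ as in
Lemma~\ref{lem:embedding},
\begin{equation}
\label{eq:errors}
  \sum_\beta\int_X|\nabla\Phi_\beta|\,
    \bigl(\omega_\beta(F)+\omega_{\beta^-}(F)\bigr)|h|\dd A\lesssim\|\mu\|,
\end{equation}
where the term $\omega_{\beta^-}$ is omitted when $|\beta|=0$.

We now attach a section $G_\beta$ to each path, and single out certain
paths as \emph{starts} and \emph{turns}. Each turn has a marked point.
Every path of level $0$ is a start, with section $G_0$. Let $|\beta|\ge1$.
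Let $\beta_0$ be the last start among the proper ancestors of $\beta$, and
put $\Delta(p)=\dist(p,Z_{\beta_0})$. If a turn has occurred between
$\beta_0$ and $\beta$, let $p^*$ be the marked point of the last one.

1. If $\Delta\ge\rho$ at both points of $Z_\beta$, then $\beta$ is a
start, and $G_\beta$ is the base of $Z_\beta$.

2. Suppose that rule 1 does not apply, and that some $p\in Z_\beta$ has
$\Delta(p)\ge2\rho$, with $|p-p^*|\ge r$ if $p^*$ is defined. Then $\beta$
is a turn with marked point $p$. If $\Delta(p)<3\rho$ we let
$G_\beta=G_{\beta_0}$. Otherwise $G_\beta$ is $G_{\beta_0}$ patched on
$B(p,3r)$.

3. In all other cases $G_\beta=G_{\beta^-}$.

Each $G_\beta$ comes from $G^*$ by at most three patches. So the sections
and their first derivatives are uniformly bounded on
$\{\delta/2\le|p|\le2\}$. A \emph{stop} is a turn, or a start of positive
level. For a stop $\beta$ we define an ancestor $\alpha(\beta)$. If
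$\beta$ is a start, it is the previous start. If $\beta$ is a turn, it is
the last start or turn before $\beta$.

\begin{lemma}
\label{lem:stopping}
The sections have the following properties.
\begin{enumerate}
\item[(a)] $G_\beta$ is analytic at all points within $2r$ of $Z_\beta$.
\item[(b)] If a stop $\beta$ is a start, both points of $Z_\beta$ are at
distance at least $r$ from $Z_{\alpha(\beta)}$.
\item[(c)] If $\beta$ is a turn, its marked point is at distance at least
$r$ from $Z_{\alpha(\beta)}$. The other point $p'$ of $Z_\beta$ is at
distance more than $\rho$ from the marked point, and
$G_\beta=G_{\beta^-}$ on $B(p',2r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (b) is rule 1, and (a) is clear for starts. Suppose that $\beta$ is
not a start. The patches of rule 2 are supported in
$\{\Delta\ge3\rho-6r\}$, so
\begin{equation}
\label{eq:frozen}
  G_\beta=G_{\beta^-}=G_{\beta_0}\quad\text{on }\{\Delta<2\rho+4r\}.
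\end{equation}
This proves (a) near a point $p\in Z_\beta$ with $\Delta(p)<2\rho$. If
$\Delta(p)\ge2\rho$, then $p$ is within $r$ of the marked point $p_1$ of
the last turn up to and including $\beta$. Thus
$B(p,2r)\subset B(p_1,3r)$. On this ball $G_\beta$ equals $G^{p_1}$ if
$\Delta(p_1)\ge3\rho$, and $G_{\beta_0}$ otherwise. It is analytic there
in both cases.

At a turn the marked point $p$ has $\Delta(p)\ge2\rho$, and the other
point has $\Delta<\rho$. With~\eqref{eq:frozen} this gives the second
statement of (c). The first is clear if $\alpha(\beta)=\beta_0$. Otherwise
$Z_{\alpha(\beta)}$ consists of $p^*$ and a point where $\Delta<\rho$, and
both are at distance at least $r$ from $p$.
\end{proof}

The smooth solution is
\begin{equation}
\label{eq:Psi}
  \Psi=G_0(F)+\sum_{|\beta|\ge1}\Phi_\beta\bigl(G_\beta(F)-G_{\beta^-}(F)\bigr).
\end{equation}
Paths far from $E$ have no stops, because $F$ is close to $F(\infty)$
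there. So the sum is finite, $\Psi$ is locally Lipschitz in $\Omega$, and
$\Psi$ is analytic near infinity. Summation by parts gives
\begin{equation*}
  \Psi=(1-\chi_1)G_0(F)+\sum_{m=1}^N(\chi_m-\chi_{m+1})
    \sum_{|\beta|=m}\varphi_\beta(x)\,G_\beta(F),
\end{equation*}
which is a convex combination. Hence $F\cdot\Psi=1$ and $|\Psi|\le C$. The
same rearrangement, and the fact that $G_0(F)$ is analytic where
$\chi_1\ne1$, show that
\begin{equation}
\label{eq:dbarPsi}
  \db\Psi=\sum_{\beta\text{ stop}}\db\Phi_\beta\,(G_\beta-G_{\beta^-})(F)
    +\sum_{m=1}^N(\chi_m-\chi_{m+1})\sum_{|\beta|=m}
      \varphi_\beta(x)\,\db\bigl[G_\beta(F)\bigr].
\end{equation}

For vectors $V$ and $G$ write $(V\wedge G)_{jk}=V_jG_k-V_kG_j$. The next
lemma replaces $G_\beta\wedge G_{\beta^-}$ by a polynomial which vanishes
on the earlier pair $Z_{\alpha(\beta)}$. Consider the linear forms
$\ell_l(p)=\sum_jl^{j-1}p_j$, $l=1,\ldots,2n-1$. For a path $\alpha$ let
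$\mathcal F_\alpha$ be the family of the $(2n-1)^2$ polynomials
\begin{equation*}
  \ell_l(p-a_\alpha)^2\,\ell_{l'}(p-b_\alpha)^2 .
\end{equation*}
Each $P\in\mathcal F_\alpha$ has norm comparable to $1$ and satisfies
$|P|\lesssim\omega_\alpha$.

\begin{lemma}
\label{lem:polynomial}
Let $\beta$ be a stop and let $D$ be an entry of
$G_\beta\wedge G_{\beta^-}$. Then there are
$P\in\mathcal F_{\alpha(\beta)}$ and a polynomial $R$, of degree at most
four and norm at most $C$, such that
\begin{equation*}
  |D-P^2R|\lesssim\omega_\beta+\omega_{\beta^-}\quad\text{on }\Sigma .
\end{equation*}
\end{lemma}

\begin{proof}
Any $n$ of the forms $\ell_l$ are independent. So, given two unit vectors,
some $\ell_l$ vanishes at neither, and by compactness some $\ell_l$ has
modulus at least $c$ at both. By Lemma~\ref{lem:stopping}(b) and (c) we
can therefore find $\varepsilon=\varepsilon(n,\delta)\in(0,r)$ and
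$P\in\mathcal F_{\alpha(\beta)}$ with $|P|\ge c$ on the balls of radius
$\varepsilon$ around both points of $Z_\beta$ if $\beta$ is a start, and
around the marked point if $\beta$ is a turn. Put $H=D/P^2$ on these
balls. For a turn put $H=0$ on the ball around the other point, where $D$
vanishes.

Let $Z'$ list those of the points $a_\beta$, $b_\beta$ which are within
$r$ of $Z_{\beta^-}$, with repetition if they coincide. By
Lemma~\ref{lem:stopping}(a), $H$ is analytic and bounded on the
$\varepsilon$-neighborhood of $Z'$, and $D=P^2H$ there. We claim that
there is a polynomial $R$ as in the statement with
\begin{equation}
\label{eq:hermite}
  |H(p)-R(p)|\lesssim\prod_{a\in Z'}|p-a|^2
  \quad\text{when }\dist(p,Z')<\varepsilon/2 .
\end{equation}
If $Z'$ is empty take $R=0$. If $Z'$ is one point $a$, take the first
order Taylor polynomial $R_a$ of $H$ at $a$. Let $Z'=(a,b)$. If
$|a-b|>\varepsilon/4$, take $R=\Lambda R_a+(1-\Lambda)R_b$, where
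\begin{equation*}
  \Lambda=3\lambda^2-2\lambda^3,\qquad
  \lambda(p)=\langle p-b,a-b\rangle/|a-b|^2 .
\end{equation*}
If $|a-b|\le\varepsilon/4$, work in the convex set $B(a,3\varepsilon/4)$
with the formula
\begin{equation*}
  H(p)=H(a)+\sum_j(p_j-a_j)\int_0^1\partial_jH\bigl(a+u(p-a)\bigr)\dd u .
\end{equation*}
Apply it four times, each time to the integrals produced by the previous
step, with centers $a$, $a$, $b$, $b$. This writes $H$ as a cubic
polynomial plus a remainder which is $O(|p-a|^2|p-b|^2)$. All constants
are controlled by Cauchy's estimates, and the claim is proved.

Since $D$ and $P^2R$ are bounded on $\Sigma$, it follows
from~\eqref{eq:hermite} that
$|D-P^2R|\lesssim\prod_{a\in Z'}|p-a|^2$ on all of $\Sigma$. If $p$ is
within $r/2$ of a point of $Z_\beta$ not listed in $Z'$, then
$\omega_{\beta^-}(p)\ge(r/2)^4$. Otherwise the product is at most
$C\omega_\beta(p)$. This finishes the proof.
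\end{proof}

\section{Proof of the corona theorem}
Guided by~\eqref{eq:dbarPsi}, we define on $X$ the matrix function
$W=W'+W''$, where
\begin{align*}
  W'&=\sum_{\beta\text{ stop}}\db\Phi_\beta\,(G_\beta\wedge G_{\beta^-})(F),\\
  W''&=\sum_{m=1}^N(\chi_m-\chi_{m+1})\sum_{|\beta|=m}
      \varphi_\beta(x)\,\db\bigl[G_\beta(F)\bigr]\wedge G_\beta(F).
\end{align*}
The theorem will follow by duality from the next estimate.

\begin{lemma}
\label{lem:main}
Let $\mu$ be an annihilating measure and $h=\widehat\mu$. Then for all $j$
and $k$,
\begin{equation*}
  \Bigl|\int_XW_{jk}\,h\dd A\Bigr|\lesssim\|\mu\| .
\end{equation*}
\end{lemma}

\begin{proof}
We treat $W''$ first. At a point of $X$ where $\chi_m\ne\chi_{m+1}$ the
distance to $E$ is at least $s_m/8$, so $|F'|\lesssim1/s_m$. By
Lemma~\ref{lem:stopping}(a), $|\db G_\beta|\lesssim\omega_\beta$ on
$\Sigma$. Hence
\begin{equation*}
  |W''|\lesssim\sum_v\frac1{s_v}\,\omega_v(F)\,\mathbf 1_{Q_v},
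\end{equation*}
and Lemma~\ref{lem:embedding} gives the required bound.

We turn to $W'$. Let $\mathcal P_d$ be the Hilbert space of polynomials of
degree at most $d$. For each path define a symmetric bilinear form on
$\mathcal P_8$ by
\begin{equation}
\label{eq:forms}
  Y_\beta(P,P')=\int\varphi_\beta(x)\,P(F)P'(F)\dd\mu
    =-\int_X\db\Phi_\beta\,P(F)P'(F)\,h\dd A .
\end{equation}
The second equality comes from~\eqref{eq:module} and~\eqref{eq:stokes}.
The trace norm of a form is that of its matrix in orthonormal bases. For
each stop let $P_\beta$ and $R_\beta$ be the polynomials given by
Lemma~\ref{lem:polynomial} for the entry $(j,k)$. By that lemma
and~\eqref{eq:errors},
\begin{equation*}
  \Bigl|\int_XW'_{jk}\,h\dd A\Bigr|
    \le\sum_{\beta\text{ stop}}\bigl|Y_\beta(P_\beta,P_\beta R_\beta)\bigr|
      +C\|\mu\| .
\end{equation*}
It remains to estimate this sum.

If $|\beta|<N$, then $Y_\beta$ is the sum of the forms of the children of
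$\beta$. So the numbers
\begin{equation*}
  g(\beta)=\sum_{\beta'\text{ child of }\beta}\|Y_{\beta'}\|_1-\|Y_\beta\|_1
\end{equation*}
are non-negative, and by telescoping
\begin{equation}
\label{eq:gain}
  \sum_{|\beta|<N}g(\beta)\le\sum_{|\beta|=N}\|Y_\beta\|_1\lesssim\|\mu\| .
\end{equation}

Fix a path $\alpha$ and $P\in\mathcal F_\alpha$. Let
$S=P\cdot\mathcal P_4\subset\mathcal P_8$, and let $S^\perp$ be its
orthogonal complement. A product of non-zero polynomials is non-zero, so
by compactness $\|PR\|\ge c\|P\|\|R\|$ for $R\in\mathcal P_4$. Every unit
vector of $S$ is therefore bounded on $\Sigma$ by $C\omega_\alpha$. Thus,
by~\eqref{eq:forms}, the restriction of $Y_\alpha$ to
$S\times\mathcal P_8$ has trace norm at most $Ce_\alpha$, where
\begin{equation*}
  e_\alpha=\int_X|\nabla\Phi_\alpha|\,\omega_\alpha(F)\,|h|\dd A .
\end{equation*}
Write $Y^S$ and $Y^\perp$ for the restrictions of a form $Y$ to
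$S\times S$ and to $S^\perp\times S^\perp$. We have just seen that
\begin{equation}
\label{eq:old}
  \|Y_\alpha\|_1\le\|Y_\alpha^\perp\|_1+Ce_\alpha .
\end{equation}
For any form $Y$ we also have the pinching inequality
\begin{equation}
\label{eq:pinching}
  \|Y^S\|_1+\|Y^\perp\|_1\le\|Y\|_1 .
\end{equation}
It holds because the block diagonal part of $Y$ is the average of $Y$ and
$OYO$, where $O$ is the diagonal matrix equal to $1$ on $S$ and $-1$ on
$S^\perp$.

Let $\mathcal B$ be the set of starts $\beta$ with $\alpha(\beta)=\alpha$,
or else the set of turns $\beta$ with $\alpha(\beta)=\alpha$, and suppose
that it is not empty. No element of $\mathcal B$ is an ancestor of
another. Let $\mathcal T$ consist of those proper ancestors of elements of
$\mathcal B$ which are equal to $\alpha$ or descend from it. Let
$\mathcal C$ consist of the children of elements of $\mathcal T$ which are
not themselves in $\mathcal T$. Then $\mathcal B\subset\mathcal C$, and
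\begin{equation*}
  \sum_{\beta\in\mathcal C}Y_\beta=Y_\alpha,\qquad
  \sum_{\beta\in\mathcal C}\|Y_\beta\|_1
    =\|Y_\alpha\|_1+\sum_{\beta\in\mathcal T}g(\beta).
\end{equation*}
Using~\eqref{eq:pinching}, the triangle inequality and~\eqref{eq:old}, we
obtain
\begin{equation*}
  \sum_{\beta\in\mathcal B}\|Y_\beta^S\|_1
    \le\sum_{\beta\in\mathcal C}\|Y_\beta\|_1-\|Y_\alpha^\perp\|_1
    \le\sum_{\beta\in\mathcal T}g(\beta)+Ce_\alpha .
\end{equation*}
If $P_\beta=P$, then $P_\beta$ and $P_\beta R_\beta$ both lie in $S$ and
have bounded norm, so
$|Y_\beta(P_\beta,P_\beta R_\beta)|\lesssim\|Y_\beta^S\|_1$.

Now add over the boundedly many $P\in\mathcal F_\alpha$, over the two
kinds of sets $\mathcal B$, and over $\alpha$. A given path belongs to at
most two of the sets $\mathcal T$. Indeed, counting the path as one of its
own ancestors, $\alpha$ must be its last start for the first kind, and its
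last start or turn for the second. Therefore
\begin{equation*}
  \sum_{\beta\text{ stop}}\bigl|Y_\beta(P_\beta,P_\beta R_\beta)\bigr|
    \lesssim\sum_{|\beta|<N}g(\beta)+\sum_\alpha e_\alpha\lesssim\|\mu\| ,
\end{equation*}
by~\eqref{eq:gain} and~\eqref{eq:errors}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B>0$, and suppose that the constant $1$ is not in the closure in
$C(\partial X)$ of the convex balanced set
\begin{equation*}
  \bigl\{F\cdot G\colon G\in\mathcal O(X)^n,\ |G|\le B\text{ on }\partial X\bigr\}.
\end{equation*}
We will show that $B\le C$. By the Hahn--Banach theorem there is a measure
$\lambda$ on $\partial X$ with $\int\mathrm d\lambda>1$, whose integral
has modulus at most $1$ on this set. By the same theorem there is a
$\C^n$-valued measure $\sigma$ on $\partial X$, of total variation at most
$1/B$, with $\int G\cdot F\dd\lambda=\int G\cdot\mathrm d\sigma$ for all
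$G\in\mathcal O(X)^n$. So the components of $\eta=F\lambda-\sigma$ are
annihilating. The measures
\begin{equation*}
  \mu_{jk}=f_k\eta_j-f_j\eta_k=f_j\sigma_k-f_k\sigma_j
\end{equation*}
are annihilating too, and $\|\mu_{jk}\|\le2/B$. By~\eqref{eq:module} their
Cauchy transforms are $h_{jk}=f_k\widehat\eta_j-f_j\widehat\eta_k$.

If $F\cdot V=0$ and $F\cdot G=1$, the Binet--Cauchy identity gives
\begin{equation*}
  \sum_{j<k}(V\wedge G)_{jk}\,h_{jk}
    =(V\cdot\widehat\eta)(G\cdot F)-(V\cdot F)(G\cdot\widehat\eta)
    =V\cdot\widehat\eta .
\end{equation*}
We apply this to each term of~\eqref{eq:dbarPsi}, taking
$G=G_{\beta^-}(F)$ in the first sum and $G=G_\beta(F)$ in the second. It
follows that $\db\Psi\cdot\widehat\eta=\sum_{j<k}W_{jk}h_{jk}$ almost
everywhere on $X$.

Formula~\eqref{eq:stokes} is valid for the components of $\Psi$. To see
this, cut $\Psi$ off near $E$, where $\widehat\eta=0$, and near infinity,
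where $\widehat\eta=O(|z|^{-2})$. Since $F\cdot\Psi=1$,
Lemma~\ref{lem:main} now yields
\begin{equation*}
  1<\int\mathrm d\lambda
    =\int\Psi\cdot\mathrm d\sigma+\int\Psi\cdot\mathrm d\eta
    =\int\Psi\cdot\mathrm d\sigma-\sum_{j<k}\int_XW_{jk}h_{jk}\dd A
    \le\frac CB .
\end{equation*}

So for $B=2C$ there is $G\in\mathcal O(X)^n$ with $|G|\le B$ and
$|1-F\cdot G|\le1/2$ on $\partial X$. By the maximum principle both
inequalities hold on $X$. Then $G/(F\cdot G)$ is an analytic solution in
the interior of $X$, bounded by $2B$. This bound does not depend on $t$.
Letting $t\to0$ and using Montel's theorem, we get a bounded solution in
$\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Let $F$ be bounded and analytic in $\Omega=\widehat\C\setminus E$, with
$|F|\ge\delta>0$. The set $E$ has zero area. We first show that every
point $\zeta$ of the sphere has a neighborhood $V$ such that
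$F\cdot G=1$ has a bounded analytic solution in $\Omega\cap V$. This is
clear if $\zeta\in\Omega$.

Let $\zeta\in E$. Take a smooth function $\varphi$, equal to $1$ near
$\zeta$, with support so small that
$E'=E\cap\operatorname{supp}\varphi$ lies on a rotated graph $\Gamma$ with
constant less than one. The function
\begin{equation*}
  F_1(z)=\varphi(z)F(z)-\frac1\pi\int\frac{F(w)\,\db\varphi(w)}{z-w}\dd A(w)
\end{equation*}
is bounded and analytic off $E'$, and $H=F-F_1$ extends analytically to a
neighborhood of $\zeta$. Choose a closed arc $I\subset\Gamma$ with
$\zeta\notin I$, and a conformal map $\psi$ of $\widehat\C\setminus I$
onto the unit disk with $\psi(\zeta)=0$. Near $\zeta$ we have
$|F_1+H(\zeta)|\ge\delta/2$, and away from $\zeta$ the function $|\psi|$
is bounded below. So Theorem~\ref{thm:main}, applied to $E'\cup I$,
provides bounded analytic $G$ and $g$ with
$(F_1+H(\zeta))\cdot G+\psi g=1$. Hence
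\begin{equation*}
  F\cdot G=1-\psi g+(H-H(\zeta))\cdot G
\end{equation*}
tends to $1$ at $\zeta$, and $G/(F\cdot G)$ is the required local
solution.

Glue finitely many local solutions by a smooth partition of unity on the
sphere which is constant near infinity. This gives a bounded $\Psi$ with
$F\cdot\Psi=1$, such that $\db\Psi$ is bounded and vanishes near infinity.
The Cauchy transform $b_{jk}$ of
$(\Psi_j\db\Psi_k-\Psi_k\db\Psi_j)\dd A$ is then bounded. The functions
$g_j=\Psi_j+\sum_kb_{jk}f_k$ are bounded and analytic in $\Omega$, and
they satisfy $\sum f_jg_j=1$.

Finally, near each of its points a simple regular $C^1$ curve is a rotated
graph with arbitrarily small Lipschitz constant. This proves the last
assertion.
\end{proof}

\providecommand{\bysame}{\leavevmode\hbox to3em{\hrulefill}\thinspace}

\end{document}
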